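\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\p}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathcal F}
\newcommand{\VV}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}

\title{Hydrodynamic limit beyond shocks for non-attractive lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Driven lattice gases are basic microscopic models for shock waves. Under Euler scaling their density is expected to follow the entropy solution of a scalar conservation law. The general methods which reach past the first shock require either an order-preserving dynamics or a diverging artificial viscosity. We consider an arbitrary irreducible, conservative dynamics of finite range on $\Z$ with bounded occupation numbers and a stationary Gibbs measure. Assuming that the macroscopic flux is convex or concave, we prove the hydrodynamic limit for all times and for all initial laws with a density profile. We treat the gas as a stochastic numerical scheme and show, in analogy with a result of Breit, Moyo and \"Offner (arXiv:2412.07613), that its limits in law are dissipative measure-valued solutions. The new tool is a microscopic entropy inequality whose test functions may depend on the random height function. It is strong enough to give uniqueness in the presence of shocks. An explicit example shows that the hydrodynamic limit can fail if the flux is neither convex nor concave.
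\end{abstract}

\maketitle

\section{Introduction}

Driven lattice gases are among the simplest many-particle systems which form shock waves. Particles hop on $\Z$ at random times, with rates that depend on the nearby sites, and their number is the only conserved quantity. Such systems serve as models for ionic conductors, traffic and growing interfaces, see \cite{KLS,Sp}. If space and time are both rescaled by a large factor $N$, the particle density is expected to converge to the entropy solution of
\begin{equation}\label{eq:CL}
\partial_tu+\partial_xF(u)=0\quad\text{in }(0,\infty)\times\R,\qquad u(0,\cdot)=u_0 .
\end{equation}
Here $F(\rho)$ is the mean current in the stationary state of density $\rho$.

This is well understood for \emph{attractive} systems, that is, for dynamics which preserve the sitewise order of configurations. After the work of Rost \cite{Ro} and Andjel and Vares \cite{AV} on Riemann data, Rezakhanlou \cite{Re1} obtained Kru\v zkov's inequalities from a coupling and treated general data. Order-preserving systems can even be handled without explicit stationary measures \cite{BGRS,Se}, and one can also work with the order of the height functions \cite{Re2}. Monotonicity is, however, a fragile property. Among the totally asymmetric nearest-neighbour exclusion processes only the one with constant rate is attractive, see Section \ref{sec:KLS}.

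Two methods are available without monotonicity. Yau's relative entropy method \cite{Ya} applies to a wide class of models \cite{OVY,TV}, but it needs a smooth solution of \eqref{eq:CL} and stops at the first shock. The stochastic compensated compactness of Fritz \cite{Fr}, Fritz and T\'oth \cite{FT} and Fritz and Nagy \cite{FN} does allow for shocks. It requires a change of the model: one adds a symmetric stirring whose rate exceeds that of the original dynamics by a factor much larger than $N^{1/2}$. The derivation of \eqref{eq:CL} beyond shocks for a fixed dynamics without monotonicity is a long-standing problem of the subject, for which we refer to \cite[Chapter 8]{KL} and \cite{FT} as background. To our knowledge it has remained open even when \eqref{eq:CL} is Burgers' equation.

In this paper we solve the problem in one dimension for convex and for concave fluxes. We allow any irreducible dynamics of finite range with bounded occupation numbers and a stationary Gibbs measure of finite range. The initial laws only need to have a density profile. We also show that, within the same class of dynamics, the statement is false for general fluxes.

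Our strategy has a parallel in numerical analysis. Breit, Moyo and \"Offner \cite{BMO} study discretisations of the stochastic Euler system in three steps. They first write the scheme in a \emph{consistency formulation}, which consists of the balance laws and a single local entropy inequality, up to errors that vanish with the mesh size. They then add the nonlinear quantities to the list of unknowns and pass to the limit in law, which gives a dissipative measure-valued solution. Finally, they identify the limit by means of the entropy, as long as a strong solution exists. Our proof has a similar outline for a lattice gas, regarded as a random scheme with mesh size $1/N$.\footnote{The stopping time which keeps the discrete solution bounded in \cite{BMO} is not needed here, since the occupation numbers are bounded.} Like those schemes, the gas comes with only one entropy. The difficulty is that one entropy inequality does not determine a measure-valued solution after a shock has formed, cf.\ Remark \ref{rmk:mv}.

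The following observation removes this obstacle. Read the configuration $\eta$ from left to right and assign to the site $i$ the entropy
\begin{equation}\label{eq:cond}
\log\mu_t(\eta_i\,|\,\eta_{<i}),
\end{equation}
where $\mu_t$ is the law at time $t$. A jump which takes place to the left of $i$ alters only the condition in \eqref{eq:cond}. By Gibbs' inequality its mean contribution is non-positive. This remains true if \eqref{eq:cond} is multiplied by any non-negative function of $\eta_{<i}$, and the number of particles to the left of $i$ is such a function. Hence the entropy inequality can be tested with nonlinear functions of the random primitive of the density. De Lellis, Otto and Westdickenberg \cite{DOW} used test functions of exactly this form to show that one entropy selects the entropy solution among the weak solutions for a convex flux, a result first proved by Panov \cite{Pa}. We adapt their argument to random measure-valued solutions.

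Entropies of marginals have been used in particle systems since Holley \cite{Ho}. The closest precedents are the work of Kosygina \cite{Ko} on the specific entropy and the large deviation bounds of Jensen and Varadhan \cite{Je,Va} for the asymmetric exclusion process. The new ingredient here is the use of configuration-dependent weights, which replaces the two-block estimate.

In Section \ref{sec:frame} we describe the models and their thermodynamics. Section \ref{sec:main} contains the concept of solution and the main results. Consistency is proved in Section \ref{sec:cons} and convergence in Section \ref{sec:conv}. Examples and the counterexample are given in Section \ref{sec:ex}, and Section \ref{sec:out} lists some questions which remain open.

\section{Mathematical framework}\label{sec:frame}

In this section we introduce the dynamics and the macroscopic flux, entropy and entropy flux. The two lemmas below are of a known type, see \cite{TV} for the first and \cite{Ge1} for the second. We prove them in the form needed later.

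\subsection{Lattice gases}
Let $\kappa\ge1$ be an integer and $E=\{0,\dots,\kappa\}$. Configurations are elements $\eta\in E^\Z$, and $(\tau_y\eta)_i=\eta_{y+i}$ is the shift. For a word $a=(a_1,\dots,a_n)\in E^n$ we write $|a|=\sum_ia_i$ and $a^k=(a_1,\dots,a_k)$.

A \emph{move} is a pair $\alpha=(a,b)$ of distinct words of a fixed length $R$ with $|a|=|b|$. Given a set of moves with rates $c_\alpha>0$, we consider the generator
\begin{equation}\label{eq:gen}
L=\sum_{y\in\Z}L_y,\qquad L_y\psi(\eta)=\sum_{\alpha=(a,b)}c_\alpha\,\one\{\eta_{(y,y+R]}=a\}\big(\psi(\eta^{y,\alpha})-\psi(\eta)\big).
\end{equation}
Here $\eta^{y,\alpha}$ is obtained by writing $b$ into the window $(y,y+R]$. Every translation invariant, conservative generator of finite range has this form. We make two assumptions.
\begin{itemize}
\item[(A1)] There are $m\geq1$ and $V:E^{m+1}\to\R$ such that, on every sufficiently large discrete torus, the measure proportional to $\exp(-\sum_iV(\eta_{i-m},\dots,\eta_i))$ is stationary.
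\item[(A2)] There is $n_0$ such that any two configurations which differ by the jump of one particle from $i$ to $i+1$ are connected by moves and reversed moves with windows in $[i-n_0,i+n_0]$.
\end{itemize}
Product measures are included in (A1), and (A2) allows totally asymmetric dynamics.

The energy of a word $a\in E^n$ is $U(a)=\sum_{i=m+1}^nV(a_{i-m},\dots,a_i)$. Two words of the same length $n>2m$ are called \emph{compatible} if they agree in their first $m$ and their last $m$ letters. Replacing a word by a compatible one inside a longer word changes the total energy by the difference of their energies. We pad each move on both sides with all possible words of length $m$, which does not change $L$. Thus we may and do assume that the two words of each move are compatible. We set $\Delta_\alpha=U(b)-U(a)$.

Assumption (A1) says that the left-hand side of \eqref{eq:w} below sums to zero over a period of any periodic configuration. In other words, it has zero sum along every closed path in the graph with vertex set $E^{R-1}$ and edge set $E^R$. This graph is strongly connected, so there is a function $w:E^{R-1}\to\R$ with
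\begin{equation}\label{eq:w}
\sum_\alpha c_\alpha\big(e^{\Delta_\alpha}\one\{\eta_{(y,y+R]}=b\}-\one\{\eta_{(y,y+R]}=a\}\big)=w_y-w_{y+1},\qquad w_y:=w(\eta_{(y,y+R)}).
\end{equation}
The current through the bond $(0,1)$ is
\[
j(\eta)=\sum_{k=1}^{R-1}\sum_\alpha c_\alpha\,\one\{\eta_{(-k,R-k]}=a\}\,\big(|a^k|-|b^k|\big).
\]

\subsection{Constitutive relations}
We recall some consequences of the Perron--Frobenius theorem, see \cite[Chapter 3]{Ge2} and \cite[Chapter 5]{Ru}. For each chemical potential $\lambda\in\R$ there is a unique Gibbs measure $\nu$ for the weights $e^{\lambda|a|-U(a)}$. It is a stationary and exponentially mixing Markov chain of order $m$, with
\begin{equation}\label{eq:markov}
\log\nu(\eta_1\,|\,\eta_{\le0})=\lambda\eta_1-V(\eta_{1-m},\dots,\eta_1)-P(\lambda)+\ell_\lambda(\tau_1\eta)-\ell_\lambda(\eta).
\end{equation}
Here $P$ is the pressure and $\ell_\lambda$ depends only on $\eta_{1-m},\dots,\eta_0$. For local $\psi$ the function $\lambda\mapsto\nu(\psi)$ is analytic, with derivative $\sum_i\Cov_\nu(\psi,\eta_i)$. Moreover $P''>0$, and the density $\rho=\nu(\eta_0)=P'(\lambda)$ ranges over $(0,\kappa)$. We write $\nu_\rho$ for the measure with density $\rho$ and define
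\begin{equation}\label{eq:FSq}
F(\rho)=\nu_\rho(j),\qquad S(\rho)=\lambda\rho-P(\lambda),\qquad q(\rho)=\lambda F(\rho)+\nu_\rho(w_0).
\end{equation}
For $\rho\in\{0,\kappa\}$ let $\nu_\rho$ be the Dirac mass at the constant configuration, and set $F=0$, $S=\nu_\rho(V)$ and $q=\nu_\rho(w_0)$. By \eqref{eq:markov} we have for all $\rho\in[0,\kappa]$
\begin{equation}\label{eq:S}
S(\rho)=\nu_\rho\big(\log\nu_\rho(\eta_1\,|\,\eta_{\le0})\big)+\nu_\rho(V).
\end{equation}

\begin{lem}\label{lem:thermo}
We have $\nu_\rho(L\psi)=0$ for all local $\psi$. The functions $F,S,q$ are continuous on $[0,\kappa]$, and $|F(\rho)|\le C\min\{\rho,\kappa-\rho\}$. On $(0,\kappa)$ they are analytic and satisfy $S''>0$ and $q'=S'F'$.
\end{lem}

\begin{proof}
No move is possible in an empty or a full window. This gives the bound on $F$, and also the first claim for $\rho\in\{0,\kappa\}$.

Let $0<\rho<\kappa$. The Gibbs property and \eqref{eq:w} give $\nu_\rho(L_y\psi)=\nu_\rho((w_y-w_{y+1})\psi)$. Hence
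\[
\sum_{|y|\le n}\nu_\rho(L_y\psi)=\Cov(w_{-n},\psi)-\Cov(w_{n+1},\psi).
\]
For fixed $\psi$ and $n\to\infty$ we obtain $\nu_\rho(L\psi)=0$. For $\psi=\sum_{-2n<i\le0}\eta_i$ and $n\geq R$ the left-hand side equals $-F(\rho)$, while the right-hand side tends to $\sum_i\Cov(w_0,\eta_i)$. Thus $\frac{\dd}{\dd\lambda}\nu_\rho(w_0)=-F$. Since $S'=\lambda$, it follows that $q'=S'F'$ and $S''=1/P''>0$.

It remains to check continuity at the end points. The measures $\nu_\rho$ converge weakly there. The first term in \eqref{eq:S} is bounded in modulus by the Shannon entropy of $\eta_1$, which tends to zero. Finally $\lambda F\to0$, because the Gibbs property at one site gives $\min\{\rho,\kappa-\rho\}\le Ce^{-|\lambda|}$.
\end{proof}

For $n\geq R$ and $a\in E^R$ we define $K_n(a;\eta)$ as follows. Resample $\eta_{[1,n]}$ with weights $\exp(-U(\eta_{(-m,n+m]}))$, keeping its sum and all other sites fixed. Then $K_n(a;\eta)$ is the probability of finding $a$ in $[1,R]$.

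\begin{lem}\label{lem:ens}
\begin{enumerate}
\item[(a)] Let $\pi$ be a shift-ergodic probability measure on $E^\Z$ and put $\hat\pi(a)=e^{U(a)}\pi(\eta_{[1,n]}=a)$ for $a\in E^n$. Suppose that $\hat\pi(a)=\hat\pi(b)$ whenever $a,b$ are compatible and $|a|=|b|$. Then $\pi=\nu_\rho$ with $\rho=\pi(\eta_0)$.
\item[(b)] For each $\rho\in[0,\kappa]$ we have $K_n(a;\cdot)\to\nu_\rho(\eta_{[1,R]}=a\,|\,\eta_{\le0})$ in $L^1(\nu_\rho)$ as $n\to\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Both claims are trivial for $\rho\in\{0,\kappa\}$, so let $0<\rho<\kappa$.

(a) Let $(a,a')$ and $(b,b')$ be compatible pairs with $|a|+|b|=|a'|+|b'|$. For every word $\xi$ the hypothesis gives $e^{U(a)+U(b)}\pi(a\xi b)=e^{U(a')+U(b')}\pi(a'\xi b')$. We sum over $\xi\in E^n$ and take the Ces\`aro limit in $n$. By ergodicity,
\begin{equation}\label{eq:prod}
\hat\pi(a)\hat\pi(b)=\hat\pi(a')\hat\pi(b').
\end{equation}
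There are words $a,b\in E^{2m+1}$ of positive probability such that the central letter of $a$ is positive and that of $b$ is less than $\kappa$. Let $b^+$ be $b$ with its central letter raised by one. By \eqref{eq:prod}, the number $e^\lambda:=\hat\pi(b^+)/\hat\pi(b)$ is positive. By \eqref{eq:prod} again, $\hat\pi(a')=e^\lambda\hat\pi(a)$ for all compatible $a,a'$ with $|a'|=|a|+1$. So $\pi$ is a Gibbs measure with chemical potential $\lambda$.

(b) The function $K_n(a;\cdot)$ is the conditional $\nu_\rho$-probability of $\{\eta_{[1,R]}=a\}$ given $\eta_{\le0}$ and $Y_n=(\sum_{i=1}^n\eta_i,\eta_{>n})$. It therefore suffices to show that the conditional laws of $Y_n$, given two different values of $\eta_{[1,R]}$, approach each other in total variation.

We use Ornstein's coupling, cf.\ \cite{Lin}. Run two copies of the chain independently until their last $m$ letters agree. Then continue in blocks of length $m+1$. Every block has conditional probability at least some $\epsilon>0$. With probability $\epsilon$ give the first copy the block $(1,0,\dots,0)$ and the second copy the block $(0,0,\dots,0)$. With probability $\epsilon$ do the opposite, and otherwise give both the same block. After each block the last $m$ letters agree again. The difference of the partial sums is a lazy simple random walk, so it reaches zero almost surely. From then on we let the two copies coincide.
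\end{proof}

\subsection{Probability framework}\label{sec:prob}
The process $\eta(t)$ is constructed from independent Poisson clocks of rate $c_\alpha$, one for each pair $(y,\alpha)$, see \cite{Lig}. When a clock rings, the move is carried out if it is possible. The \emph{height function} $h_i(t)$ satisfies $h_0(0)=0$ and $h_i-h_{i-1}=\eta_i$, and $h_i(0)-h_i(t)$ is the net number of particles which have crossed the bond $(i,i+1)$. We set
\[
H^N(t,x)=N^{-1}h_{\lfloor Nx\rfloor}(Nt).
\]
The initial law may depend on $N$. We only assume that it has a measurable density profile $u_0:\R\to[0,\kappa]$, in the sense that
\begin{equation}\label{eq:init}
H^N(0,x)\to H_0(x):=\int_0^xu_0\,\dd x'\quad\text{in probability for every }x\in\R.
\end{equation}
We have $0\le h_i-h_{i-1}\le\kappa$. Also, $|h_i(t)-h_i(s)|$ is at most $\kappa R$ times the number of rings in $[s,t]$ of the clocks with $i-R<y<i$. By the law of large numbers for these clocks, every subsequence of $(H^N)$ has a further subsequence which converges in law, locally uniformly. The limit $H$ is a random function with a deterministic Lipschitz constant, and $H(0,\cdot)=H_0$.

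\section{Concept of solutions and main results}\label{sec:main}

\subsection{Measure-valued solutions}
We record the local density $\rho$ together with the value $z$ of the height. For a function $G(t,x,z)$ we write
\[
D_tG=\partial_tG-F(\rho)\,\partial_zG,\qquad D_xG=\partial_xG+\rho\,\partial_zG .
\]

\begin{dfn}[Dissipative measure-valued solution]\label{dfn:mv}
Let $H$ be a random function on $[0,\infty)\times\R$ with a deterministic Lipschitz constant and $H(0,\cdot)=H_0$. We call $H$ a dissipative measure-valued solution to \eqref{eq:CL} if for every box $\OO=(0,T)\times(-A,A)$ there is a measure $\VV$ on $\OO\times\R\times[0,\kappa]$ with the following properties.
\begin{enumerate}
\item[(a)] The $(t,x,z)$-marginal of $\VV$ is $\dd t\,\dd x\,\p(H(t,x)\in\dd z)$.
\item[(b)] For all $G\in C_c^\infty(\OO\times\R)$ we have\footnote{The variable $z$ is bounded on the support of $\VV$, so compact support in $z$ is immaterial.}
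\begin{equation}\label{eq:mvmass}
\int D_tG\,\dd\VV=\int D_xG\,\dd\VV=0 .
\end{equation}
\item[(c)] If in addition $G\ge0$, then
\begin{equation}\label{eq:mvent}
\int\big(S(\rho)\,D_tG+q(\rho)\,D_xG\big)\,\dd\VV\ge0 .
\end{equation}
\end{enumerate}
\end{dfn}

\begin{rmk}\label{rmk:mv}
Let $\langle\cdot\rangle$ be the conditional mean under $\VV$ given $(t,x)$. The choices $G=\phi(t,x)z$ in \eqref{eq:mvmass} and $G=\phi(t,x)$ in \eqref{eq:mvent} give
\begin{equation}\label{eq:usual}
\partial_x\E H=\langle\rho\rangle,\qquad\partial_t\E H=-\langle F\rangle,\qquad\partial_t\langle S\rangle+\partial_x\langle q\rangle\le0 .
\end{equation}
This is the usual measure-valued formulation \cite{DiP} with a single entropy. It does not imply uniqueness. Take for instance $F=S=\rho^2/2$ on $\R$ and the stationary shock from $1$ to $-1$. For $0<\sigma\le1/\sqrt3$, a second solution is obtained by filling the wedge $|x|<\sigma t$ with the uniform distribution on the two points $\pm\sqrt{1+2\sigma}$. The dependence of $G$ on $z$ in \eqref{eq:mvent} is therefore essential.
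\end{rmk}

\subsection{Entropy solutions}\label{sec:visc}
Suppose that $F$ is Lipschitz, and extend it to a Lipschitz function on $\R$. By the bound in Lemma \ref{lem:thermo}, this is possible whenever $F$ is convex or concave. The primitive form of \eqref{eq:CL} is
\begin{equation}\label{eq:HJ}
\partial_tH+F(\partial_xH)=0 .
\end{equation}
A Lipschitz function $H$ is a viscosity subsolution if $\partial_t\zeta+F(\partial_x\zeta)\le0$ at every strict local maximum of $H-\zeta$ in $\{t>0\}$, for all smooth $\zeta$. Supersolutions are defined with minima and the opposite inequality. We use two classical facts.
\begin{itemize}
\item A Lipschitz subsolution lies below every Lipschitz supersolution with the same initial value, see \cite{CL,Is}.
\item There is a Lipschitz viscosity solution $H^*$ with initial value $H_0$, and $u=\partial_xH^*$ is the entropy solution to \eqref{eq:CL} in the sense of Kru\v zkov \cite{Kr}, see \cite{CL,KR}.
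\end{itemize}

\subsection{Consistency and convergence}
Our first result needs no condition on the flux.

\begin{thm}\label{thm:cons}
Assume \textup{(A1)}, \textup{(A2)} and \eqref{eq:init}. Every limit in law of a subsequence of $(H^N)$ is a dissipative measure-valued solution in the sense of Definition \ref{dfn:mv}.
\end{thm}

The main result is the hydrodynamic limit for all times.

\begin{thm}\label{thm:main}
Assume \textup{(A1)}, \textup{(A2)} and \eqref{eq:init}, and suppose that $F$ is convex or concave on $[0,\kappa]$. Let $u$ be the entropy solution to \eqref{eq:CL}.
\begin{enumerate}
\item[(a)] For all $T>0$ and $\phi\in C_c(\R)$,
\[
\sup_{t\le T}\Big|\frac1N\sum_i\phi\Big(\frac iN\Big)\eta_i(Nt)-\int_\R\phi(x)\,u(t,x)\,\dd x\Big|\to0\quad\text{in probability.}
\]
\item[(b)] If $F\not\equiv0$, then local equilibrium holds: for all local $\psi$ and all $\phi\in C_c((0,\infty)\times\R)$,
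\[
\int_0^\infty\frac1N\sum_i\phi\Big(t,\frac iN\Big)\psi(\tau_i\eta(Nt))\,\dd t\to\int_0^\infty\!\!\int_\R\phi\;\nu_{u(t,x)}(\psi)\,\dd x\,\dd t\quad\text{in }L^1(\p).
\]
\end{enumerate}
\end{thm}

For attractive systems the shape of the flux plays no role \cite{Re1}. Here the hypothesis on $F$ cannot simply be omitted.

\begin{prop}\label{prop:counter}
There are a lattice gas with $\kappa=1$, satisfying \textup{(A1)} with $V=0$ and \textup{(A2)}, and initial data satisfying \eqref{eq:init}, for which the density converges to a weak solution of \eqref{eq:CL} that is not the entropy solution.
\end{prop}

\section{Consistency}\label{sec:cons}

This section contains the proof of Theorem \ref{thm:cons}. We fix a subsequence along which $H^N\to H$ in law, and a box $\OO=(0,T)\times(-A,A)$. Constants may depend on the model, the box and the test functions, but not on $N$.

We first pass to a finite system. Let $v=R^2\sum_\alpha c_\alpha$, $A'=A+2+vT$ and $M=\lceil A'N\rceil$. Consider the process on $\{-M,\dots,M\}$ which uses only the clocks whose windows lie in this interval. We start it from the restriction of $\eta(0)$, except that with probability $1/N$ we start it from a uniformly distributed configuration.

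The front of the discrepancies between the two processes advances from either boundary by at most $R$ sites at a time, at a rate at most $R\sum_\alpha c_\alpha$. So, with probability tending to one, the processes agree on $|i|\le(A+1)N$ up to time $NT$. By \eqref{eq:init}, the function
\begin{equation}\label{eq:height}
h_i=NH_0(-A')+\sum_{k=-M}^i\eta_k
\end{equation}
of the finite system differs there from the original height by $o(N)$ in probability.

For the rest of this section $\eta$, $h$ and $L$ refer to the finite system, and time is accelerated by $N$. Its law $\mu_t$ is smooth in $t$ and gives positive mass to every configuration. We write $\E$ for the mean under $\mu_t$, and $\FF_i$ for the $\sigma$-algebra generated by $\eta_{\le i}=(\eta_{-M},\dots,\eta_i)$. Note that $h_i$ is $\FF_i$-measurable.

\subsection{The consistency formulation}
Let $\mu_t(\eta_{\le i})$ be the marginal probability and $f_i=\mu_t(\eta_{\le i})\,e^{U(\eta_{\le i})}$. For $i\ge-M+m$, the entropy of the site $i$ is
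\[
s_i=\log\frac{f_i}{f_{i-1}}=\log\mu_t(\eta_i\,|\,\eta_{<i})+V(\eta_{i-m},\dots,\eta_i).
\]
Let $p_y$ be the conditional law of $\eta_{(y,y+R]}$ given $\FF_y$. It takes values in the simplex $\mathcal P(E^R)$. For $p\in\mathcal P(E^R)$ and a word $a$ of length at most $R$, we write $p(a)$ for the probability of beginning with $a$, and $\hat p(a)=e^{U(a)}p(a)$.

Fix a move $\alpha=(a,b)$ at position $y$ and let $\chi=\one\{\eta_{(y,y+R]}=a\}$. On $\{\chi=1\}$ we put $r_i=f_i(\eta^{y,\alpha})/f_i(\eta)$. We do not display the dependence of $\chi$ and $r_i$ on $(y,\alpha)$. Clearly $r_i=1$ for $i\le y$. Since $a$ and $b$ are compatible,
\begin{equation}\label{eq:r}
r_{y+k}=\frac{\hat p_y(b^k)}{\hat p_y(a^k)}\quad(1\le k\le R),\qquad r_i=e^{\Delta_\alpha}\frac{\mu_t(\eta^{y,\alpha}_{\le i})}{\mu_t(\eta_{\le i})}\quad(i\ge y+R).
\end{equation}
In particular, $(\chi r_i)_{i\ge y+R}$ is a martingale with respect to $(\FF_i)$. By \eqref{eq:w}, for $i\geq y+R$ and every $\FF_y$-measurable $\varphi$,
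\begin{equation}\label{eq:rw}
\sum_\alpha c_\alpha\E[\varphi\,\chi\,(r_i-1)]=\E[\varphi\,(w_y-w_{y+1})].
\end{equation}

Let $\Xi(r)=r-1-\log r$. We shall use the elementary bounds
\begin{equation}\label{eq:Xi}
(r-1)^2\le2\max\{1,r\}\,\Xi(r)\quad(r>0),\qquad(1-r)\log\frac1r\le2\,\Xi(r)\quad(0<r\le1).
\end{equation}
The next lemma is the usual bound on the entropy production \cite{GPV}. It plays the part of the weak BV estimate in \cite{BMO}.

\begin{lem}\label{lem:diss}
Let $d_{y,\alpha}=p_y(a)\,\Xi\big(e^{\Delta_\alpha}p_y(b)/p_y(a)\big)$. Then
\[
\int_0^T\sum_{y,\alpha}c_\alpha\E[d_{y,\alpha}]\,\dd t\le\int_0^T\sum_{y,\alpha}c_\alpha\E[\chi\,\Xi(r_M)]\,\dd t\le C .
\]
\end{lem}

\begin{proof}
We have $\E[d_{y,\alpha}]=\E[\chi\,\Xi(r_{y+R})]$, so the first bound follows from Jensen's inequality. Since $\E[\partial_t\log f_M]=0$, identity \eqref{eq:rw} gives
\[
\frac1N\frac{\dd}{\dd t}\E[\log f_M]=\sum_{y,\alpha}c_\alpha\E[\chi\log r_M]=\sum_y\E[w_y-w_{y+1}]-\sum_{y,\alpha}c_\alpha\E[\chi\,\Xi(r_M)].
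\]
The first sum on the right telescopes. The quantity $\E[\log f_M]$ is the mean energy minus the Shannon entropy, so its modulus is at most $CN$. Integration in time finishes the proof.
\end{proof}

As in \cite{BMO}, we keep among the unknowns the quantities whose limit is not yet identified. Here these are the conditional laws. Extend $\eta$ by zero and set
\[
Z_y(t)=\Big(t,\frac yN,\frac{h_y}N,\tau_y\eta,p_y\Big),\qquad\int\Psi\,\dd\Q^N=\int_0^T\frac1N\sum_{|y|\le AN}\E[\Psi(Z_y(t))]\,\dd t .
\]
The measures $\Q^N$ have bounded mass and live on a fixed compact set of points $(t,x,z,\eta,p)$. On this set we define, with $0\log0=0$,
\begin{align*}
\Sigma&=\sum_{e\in E}p(e)\log p(e)+V(\eta_{1-m},\dots,\eta_1),\\
J_k&=\sum_\alpha c_\alpha\Big(p(a)\log\hat p(a^k)-e^{\Delta_\alpha}p(b)\log\hat p(b^k)\Big),\qquad1\le k<R.
\end{align*}
These functions are continuous, because $p(a)\le p(a^k)$ and $p(b)\le p(b^k)$. For $G\in C_c^\infty(\OO\times\R)$ and an integer $g\ge R$ we also set
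\[
T_g=\partial_tG-j(\tau_{1-g}\eta)\,\partial_zG,\qquad X_{g,k}=\partial_xG+\eta_{k+1-g}\,\partial_zG .
\]

\begin{prop}[Consistency formulation]\label{prop:cons}
For fixed $G$ and $g$ we have
\begin{equation}\label{eq:consmass}
\int T_g\,\dd\Q^N=O(N^{-1}),\qquad\int X_{g,0}\,\dd\Q^N=O(N^{-1}).
\end{equation}
If $G\ge0$, then
\begin{equation}\label{eq:consent}
\int\Big(T_g\,\Sigma+X_{g,R-1}\,w_0+\sum_{k=1}^{R-1}X_{g,k}\,J_k\Big)\dd\Q^N\ge-CN^{-1/2}.
\end{equation}
\end{prop}

\begin{proof}
Let $\varphi_i=G(t,i/N,h_{i-g}/N)$ for $|i|<AN$, and $\varphi_i=0$ otherwise. Then $\varphi_i$ is $\FF_{i-g}$-measurable. A move at $y$ can change $h_{i-g}$ only if $y<i-g<y+R$, and in that case $y+R\le i-1$. Hence $L\varphi_i$ is $\FF_{i-1}$-measurable. Since $Lh_i=-j(\tau_i\eta)$ away from the boundary, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\begin{aligned}
(\partial_t+NL)\varphi_{y+1}&=T_g(Z_y)+O(N^{-1}),\\
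N(\varphi_{y+k+1}-\varphi_{y+k})&=X_{g,k}(Z_y)+O(N^{-1}),\qquad0\le k<R.
\end{aligned}
\end{equation}
Now \eqref{eq:consmass} follows from $\int_0^T\frac{\dd}{\dd t}\E[\varphi_i]\,\dd t=0$ and $\sum_y(\varphi_{y+1}-\varphi_y)=0$.

Let $G\ge0$ and consider the weighted entropy
\[
\Phi(t)=\frac1N\sum_i\E[\varphi_is_i].
\]
Conditional probabilities sum to one, so $\E[\partial_ts_i\,|\,\FF_{i-1}]=0$ and hence $\E[\varphi_i\partial_ts_i]=0$. A move changes $s_i$ by $\log(r_i/r_{i-1})$. Therefore
\begin{equation}\label{eq:Phi}
\Phi'=\frac1N\sum_y\E\big[s_{y+1}(\partial_t+NL)\varphi_{y+1}\big]+\sum_{y,\alpha}c_\alpha\sum_{i>y}\E\Big[\chi\,\varphi_i(\eta^{y,\alpha})\log\frac{r_i}{r_{i-1}}\Big].
\end{equation}
In the first sum the factor $(\partial_t+NL)\varphi_{y+1}$ is $\FF_y$-measurable, so we may replace $s_{y+1}$ by $\Sigma(Z_y)$. We split the second sum according to the position of $i$.

\emph{Sites to the right of the move.} Let $i>y+R$. The factor $\chi\,\varphi_i(\eta^{y,\alpha})$ is non-negative and $\FF_{i-1}$-measurable. On $\{\chi=1\}$ we have $\E[r_i/r_{i-1}\,|\,\FF_{i-1}]=1$. By Jensen's inequality,
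\begin{equation}\label{eq:key}
\E\Big[\chi\,\varphi_i(\eta^{y,\alpha})\log\frac{r_i}{r_{i-1}}\Big]\le0 .
\end{equation}

\emph{Sites inside the window.} For $y<i\le y+R$ the weight $\varphi_i$ is $\FF_y$-measurable and is not changed by the move. Summation by parts gives
\begin{equation}\label{eq:sbp}
\sum_{i=y+1}^{y+R}\varphi_i\log\frac{r_i}{r_{i-1}}=\varphi_{y+R}\log r_{y+R}-\sum_{k=1}^{R-1}(\varphi_{y+k+1}-\varphi_{y+k})\log r_{y+k}.
\end{equation}
For the first term on the right we use $\log r\le r-1$ and \eqref{eq:rw}, which yield
\begin{equation}\label{eq:wterm}
\sum_{y,\alpha}c_\alpha\E[\chi\,\varphi_{y+R}\log r_{y+R}]\le\sum_y\E[\varphi_{y+R}(w_y-w_{y+1})]=\sum_y\E[(\varphi_{y+R}-\varphi_{y+R-1})\,w_y].
\end{equation}
For the remaining terms, \eqref{eq:r} gives
\begin{equation}\label{eq:Jterm}
-\sum_\alpha c_\alpha\E[\chi\log r_{y+k}\,|\,\FF_y]=J_k(Z_y)+\sum_\alpha c_\alpha\big(e^{\Delta_\alpha}p_y(b)-p_y(a)\big)\log\hat p_y(b^k).
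\end{equation}
To bound the last sum, write $\sigma=p_y(a)$, $\sigma'=e^{\Delta_\alpha}p_y(b)$ and $\bar\sigma=\max\{\sigma,\sigma'\}\le C$. Since $p_y(b)\le p_y(b^k)\le1$,
\[
|\log\hat p_y(b^k)|\le C+|\log\sigma'|\le C+|\log\bar\sigma|+\log^+(\sigma/\sigma').
\]
By \eqref{eq:Xi} we have $|\sigma-\sigma'|\le(2\bar\sigma d_{y,\alpha})^{1/2}$ and $|\sigma-\sigma'|\log^+(\sigma/\sigma')\le2d_{y,\alpha}$. So the last sum in \eqref{eq:Jterm} is bounded in modulus by $C\sum_\alpha(d_{y,\alpha}^{1/2}+d_{y,\alpha})$. In \eqref{eq:sbp} it is multiplied by an $\FF_y$-measurable factor of size $O(N^{-1})$. By Lemma \ref{lem:diss} and the Cauchy--Schwarz inequality, its total contribution is at most
\[
\frac CN\int_0^T\sum_{y,\alpha}\E\big[d_{y,\alpha}^{1/2}+d_{y,\alpha}\big]\dd t\le CN^{-1/2}.
\]
We integrate \eqref{eq:Phi} over $(0,T)$ and use $\Phi(0)=\Phi(T)=0$. Inserting \eqref{eq:taylor} and \eqref{eq:key}--\eqref{eq:Jterm}, we obtain \eqref{eq:consent}.
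\end{proof}

\subsection{Compactness argument}
Along a further subsequence, $\Q^N$ converges weakly to a finite measure $\Q$. Its $(t,x,z)$-marginal is $\dd t\,\dd x\,\p(H(t,x)\in\dd z)$. Conditional laws under $\Q$ refer to the normalised measure. Part (a) of the next proposition is the one-block estimate of \cite{GPV}. Part (b) says that the distant sites on the left give no more information on the next few sites than the local density does.

\begin{prop}\label{prop:local}
The density $\rho=\lim_n\frac1n\sum_{i=1}^n\eta_i$ exists $\Q$-a.e., and the following holds.
\begin{enumerate}
\item[(a)] The conditional law of $\eta$ given $(t,x,z,\rho)$ is $\nu_\rho$.
\item[(b)] We have $p=\nu_\rho(\eta_{[1,R]}\in\cdot\,|\,\eta_{\le0})$ $\Q$-a.e.
\end{enumerate}
\end{prop}

\begin{proof}
Let $a,b$ be compatible words with $|a|=|b|$, and let $I\subset\Z$ be an interval of their length. Put
\[
\delta_y(a,b)=\sum_\xi\big|e^{U(a)}\mu_t(a,\xi)-e^{U(b)}\mu_t(b,\xi)\big|,
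\]
where the word is placed in $y+I$ and $\xi$ runs over the configurations outside $y+I$. We claim that
\begin{equation}\label{eq:delta}
\int_0^T\frac1N\sum_{|y|\le AN}\delta_y(a,b)\,\dd t\to0 .
\end{equation}
If $(a,b)$ is a move, then $\delta_y(a,b)=e^{U(a)}\E[\chi|1-r_M|]\le C\,\E[\chi\,\Xi(r_M)]^{1/2}$ by \eqref{eq:Xi}, and \eqref{eq:delta} follows from Lemma \ref{lem:diss}. In general, $a$ can be turned into $b$ by nearest-neighbour jumps. By (A2) there is a larger interval $I'$ such that, for each choice of the letters in $I'\setminus I$, the two extended words are connected by moves and reversed moves inside $I'$. There are finitely many such choices, so \eqref{eq:delta} follows from the triangle inequality.

Replacing $a$ by $b$ changes $h_y/N$ by $O(N^{-1})$. Hence \eqref{eq:delta} yields
\begin{equation}\label{eq:canon}
e^{U(a)}\int\one\{\eta_I=a\}\,\Psi\,\dd\Q=e^{U(b)}\int\one\{\eta_I=b\}\,\Psi\,\dd\Q
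\end{equation}
for all continuous, and then all bounded measurable, functions $\Psi$ of $(t,x,z,\eta_{\Z\setminus I})$. If $a$ and $b$ agree at all sites $i\le0$ of $I$, the replacement does not change $p_y$. In that case $\Psi$ may depend on $p$ as well.

(a) Since $h_{y+1}-h_y$ is bounded, the law of $(t,x,z,\eta)$ under $\Q$ is invariant under shifts of $\eta$. By the ergodic decomposition, $\frac1n\sum_{i=1}^n\delta_{\tau_i\eta}$ converges a.e.\ to an ergodic measure $\pi$, and the conditional law of $\eta$ given $(t,x,z,\pi)$ is $\pi$. The measure $\pi$ does not depend on $\eta_I$, so we may take $\Psi=\Psi(\pi)$ in \eqref{eq:canon}. Thus almost every $\pi$ satisfies the hypothesis of Lemma \ref{lem:ens}(a), and $\pi=\nu_\rho$.

(b) Let $\mathcal G$ be the $\sigma$-algebra generated by $(p,\eta_{\le0})$ and let $a\in E^R$. For continuous $\Psi(p,\eta_{\le0})$ we have $\int(\one\{\eta_{[1,R]}=a\}-p(a))\Psi\,\dd\Q^N=0$ by the definition of $p_y$. In the limit this gives $p(a)=\Q(\eta_{[1,R]}=a\,|\,\mathcal G)$.

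Now apply \eqref{eq:canon} with $I=(-m,n+m]$, where $\Psi$ is allowed to depend on $p$. It shows that $K_n(a;\eta)$ is the conditional probability of $\{\eta_{[1,R]}=a\}$ given $\mathcal G$, $\sum_{i=1}^n\eta_i$ and $\eta_{>n}$. Hence
\[
p(a)=\Q\big(K_n(a;\eta)\,\big|\,\mathcal G\big)\qquad\text{for all }n\ge R.
\]
By part (a), Lemma \ref{lem:ens}(b) and dominated convergence, $K_n(a;\eta)$ tends to $\nu_\rho(\eta_{[1,R]}=a\,|\,\eta_{\le0})$ in $L^1(\Q)$. This limit is $\mathcal G$-measurable up to null sets, because $\rho$ is also the density of $\eta_{\le0}$. The claim follows.
\end{proof}

\subsection{Passage to the limit}
Let $\VV$ be the image of $\Q$ under $(t,x,z,\eta,p)\mapsto(t,x,z,\rho)$. It satisfies Definition \ref{dfn:mv}(a). All integrands in Proposition \ref{prop:cons} are continuous, so we can let $N\to\infty$ for fixed $g$. We then average over $g\in\{R,\dots,R+n\}$ and let $n\to\infty$. By Proposition \ref{prop:local}(a) and the ergodic theorem, the averages of $T_g$ and $X_{g,k}$ converge boundedly and $\Q$-a.e.\ to $D_tG$ and $D_xG$. This proves \eqref{eq:mvmass}. For $G\ge0$ it also gives
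\begin{equation}\label{eq:almost}
\int\Big(\Sigma\,D_tG+\Big(w_0+\sum_{k=1}^{R-1}J_k\Big)D_xG\Big)\dd\Q\ge0 .
\end{equation}

It remains to compute conditional means given $(t,x,z,\rho)$, for which we use Proposition \ref{prop:local}. By \eqref{eq:S}, the mean of $\Sigma$ is $S(\rho)$. If $\rho\in\{0,\kappa\}$, then $p(a)=p(b)=0$ for every move, and so $J_k=0$. Let $0<\rho<\kappa$. On $\{\eta_{[1,R]}=a\}$, formula \eqref{eq:markov} and the compatibility of $a$ and $b$ give
\[
\log\frac{\hat p(a^k)}{\hat p(b^k)}=\lambda\big(|a^k|-|b^k|\big)+\ell_\lambda(\tau_k\eta)-\ell_\lambda(\tau_k\eta^{0,\alpha}),\qquad1\le k\le R .
\]
For $k=R$ the right-hand side vanishes, which means that $e^{\Delta_\alpha}p(b)=p(a)$. By translation invariance, the mean of $\sum_kJ_k$ is therefore
\[
\lambda\,\nu_\rho(j)-\sum_{k=1}^{R-1}\nu_\rho(L_{-k}\ell_\lambda)=\lambda F(\rho)-\nu_\rho(L\ell_\lambda)=\lambda F(\rho).
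\]
Here we used that moves at $y\ge0$ or $y\le-R$ do not change $\eta_{1-m},\dots,\eta_0$, and then Lemma \ref{lem:thermo}. In all cases the mean of $w_0+\sum_kJ_k$ equals $q(\rho)$, see \eqref{eq:FSq}. So \eqref{eq:almost} is \eqref{eq:mvent}, and Theorem \ref{thm:cons} is proved.

\section{Convergence}\label{sec:conv}

We now derive Theorem \ref{thm:main} from a uniqueness result for dissipative measure-valued solutions. Throughout this section $F$ is convex or concave. It is analytic in $(0,\kappa)$ and vanishes at both end points. Hence either $F\equiv0$ or $F'$ is strictly monotone.

\subsection{Uniqueness}
For $\rho,\rho'\in[0,\kappa]$ we consider Tartar's expression \cite{Ta}
\[
B(\rho,\rho')=(\rho-\rho')\big(q(\rho)-q(\rho')\big)-\big(F(\rho)-F(\rho')\big)\big(S(\rho)-S(\rho')\big).
\]
Since $q'=S'F'$, we have
\begin{equation}\label{eq:B}
B(\rho,\rho')=\frac12\int_{\rho'}^\rho\!\int_{\rho'}^\rho\big(F'(\xi)-F'(\xi')\big)\big(S'(\xi)-S'(\xi')\big)\,\dd\xi\,\dd\xi' .
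\end{equation}
At the end points this holds by continuity and monotone convergence. Off the diagonal, $B$ is thus positive if $F$ is strictly convex and negative if $F$ is strictly concave. The test functions in the next proof are those of \cite{DOW}. We apply them to the two deterministic envelopes of $H$.

\begin{prop}\label{prop:unique}
If $F$ is convex or concave, then every dissipative measure-valued solution $H$ equals the viscosity solution $H^*$ almost surely.
\end{prop}

\begin{proof}
Let $H_-(t,x)$ and $H_+(t,x)$ be the essential infimum and the essential supremum of the random variable $H(t,x)$. Both functions are Lipschitz and equal $H_0$ at $t=0$. In every box, the support of the $(t,x,z)$-marginal of $\VV$ lies between their graphs. It contains both graphs, because $H$ has a deterministic Lipschitz constant. We show that $H_-$ is a supersolution and $H_+$ is a subsolution of \eqref{eq:HJ}. The comparison principle then gives $H_+\le H^*\le H_-$, which is the claim.

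Let $\zeta$ be smooth, and suppose that $H_--\zeta$ has a strict local minimum with value $0$ at a point $(t_0,x_0)$ of a box $\OO$. Let $\omega\ge0$ be a smooth cut-off function which equals one near $(t_0,x_0)$ and is supported in a ball on which the minimum is strict. Let $\beta$ be smooth, with $\beta=0$ on $(-\infty,0]$ and $\beta'>0$ on $(0,\infty)$. For $\delta>0$ we take
\[
G=\omega(t,x)\,\beta\big(\delta+\zeta(t,x)-z\big).
\]
On the support of $\VV$, the argument of $\beta$ can be positive only where $H_--\zeta<\delta$. Within the support of $\omega$ this set shrinks to $(t_0,x_0)$ as $\delta\to0$. For small $\delta$ we therefore have $\VV$-a.e.
\[
D_tG=\omega\beta'\,\big(\partial_t\zeta+F(\rho)\big),\qquad D_xG=\omega\beta'\,\big(\partial_x\zeta-\rho\big).
\]
The measure $\omega\beta'\,\dd\VV$ has positive mass, since $(t_0,x_0,H_-(t_0,x_0))$ belongs to the support of the marginal. We normalise it and let $\delta\to0$. Along a subsequence, its $\rho$-marginal converges to a probability measure $\vartheta$ on $[0,\kappa]$. From \eqref{eq:mvmass} we obtain
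\begin{equation}\label{eq:touch}
\partial_x\zeta(t_0,x_0)=\vartheta(\rho),\qquad\partial_t\zeta(t_0,x_0)=-\vartheta(F).
\end{equation}
With this, \eqref{eq:mvent} becomes $\Cov_\vartheta(F,S)-\Cov_\vartheta(\rho,q)\ge0$, that is,
\begin{equation}\label{eq:Bsign}
\iint B(\rho,\rho')\,\vartheta(\dd\rho)\,\vartheta(\dd\rho')\le0 .
\end{equation}
By \eqref{eq:touch} we have to show that $F(\vartheta(\rho))\ge\vartheta(F)$. If $F$ is concave, this is Jensen's inequality. If $F$ is strictly convex, then \eqref{eq:B} and \eqref{eq:Bsign} force $\vartheta$ to be a Dirac mass, and equality holds. So $H_-$ is a supersolution.

At a strict local maximum of $H_+-\zeta$ with value $0$ we use $G=\omega\,\beta(\delta+z-\zeta)$ instead. The same argument yields \eqref{eq:touch}, and \eqref{eq:Bsign} with the opposite sign. Now we need $F(\vartheta(\rho))\le\vartheta(F)$. If $F$ is convex, this is Jensen's inequality. If $F$ is strictly concave, then $\vartheta$ is again a Dirac mass. So $H_+$ is a subsolution.
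\end{proof}

\subsection{The hydrodynamic limit}
\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section \ref{sec:prob}, Theorem \ref{thm:cons} and Proposition \ref{prop:unique}, the whole sequence $H^N$ converges to $H^*$ locally uniformly in probability. For smooth $\phi$, part (a) follows by summation by parts, since $u=\partial_xH^*$. It extends to $\phi\in C_c(\R)$ because the occupation numbers are bounded.

For (b), choose a box $\OO$ which contains the support of $\phi$, and let $\Q$ be any limit point of $(\Q^N)$. By \eqref{eq:usual}, and since $H^*$ solves \eqref{eq:HJ} almost everywhere, we have $\langle\rho\rangle=u$ and $\langle F\rangle=F(u)$. As $F$ is strictly convex or strictly concave, it follows that $\rho=u(t,x)$ $\Q$-a.e. Let $\psi_n=\frac1n\sum_{i=1}^n\psi\circ\tau_i$ and $\theta\in C(\overline\OO)$. Proposition \ref{prop:local}(a) gives
\[
\lim_{N\to\infty}\int_0^T\frac1N\sum_{|y|\le AN}\E\Big|\psi_n(\tau_y\eta(Nt))-\theta\Big(t,\frac yN\Big)\Big|\,\dd t=\int_\OO\nu_{u(t,x)}\big(|\psi_n-\theta(t,x)|\big)\,\dd x\,\dd t .
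\]
As $n\to\infty$, the right-hand side tends to $\|\nu_u(\psi)-\theta\|_{L^1(\OO)}$, which can be made arbitrarily small by the choice of $\theta$. Since $\phi$ is uniformly continuous, replacing $\psi$ by $\psi_n$ in the sum in (b) causes an error which vanishes as $N\to\infty$. This proves (b).
\end{proof}

\section{Examples}\label{sec:ex}
In this section $\kappa=1$. We write $n_a$ for the number of occurrences of the word $a$ in a configuration on a torus. In all examples the jump $10\to01$ has a positive rate in every environment, so (A2) holds.

\subsection{Exclusion with speed change}
Let $L_{\mathrm T}$ be the generator in which $10\to01$ occurs at rate one. Let $\tilde L$ be any generator of the form \eqref{eq:gen} which satisfies (A1) with $V=0$. Its flux $\tilde F$ is a polynomial. The flux of $\gamma L_{\mathrm T}+\tilde L$ is $\gamma\rho(1-\rho)+\tilde F(\rho)$, so Theorem \ref{thm:main} applies as soon as $\gamma>0$ and $2\gamma\ge\max_{[0,1]}\tilde F''$. If $\tilde L$ is reversible, then $\tilde F=0$. In this case we obtain Burgers' equation for every $\gamma>0$, and no gradient condition on $\tilde L$ is needed.

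\subsection{The Katz--Lebowitz--Spohn model}\label{sec:KLS}
In the totally asymmetric version of the model from \cite{KLS}, a particle jumps from $i$ to an empty site $i+1$ at rate
\[
c(\eta)=1+\delta+(\varepsilon-\delta)\eta_{i-1}-(\varepsilon+\delta)\eta_{i+2},\qquad|\delta|,|\varepsilon|<1 .
\]
Let $V(\eta_0,\eta_1)=\beta\eta_0\eta_1$ with $e^{-\beta}=(1-\varepsilon)/(1+\varepsilon)$. The total rate out of a configuration is $(1+\delta)n_{10}+(\varepsilon-\delta)n_{110}-(\varepsilon+\delta)n_{101}$. The total rate into it, weighted with the ratio of the Gibbs weights, is the same expression with $n_{01}$ and $n_{011}$ in place of $n_{10}$ and $n_{110}$. The two agree on a torus, so (A1) holds.

The measure $\nu_\rho$ is a two-state Markov chain with
\[
\nu_\rho(10)=\sigma\rho(1-\rho),\qquad\sigma=\frac2{1+\sqrt{1-4(1-e^{-\beta})\rho(1-\rho)}},
\]
and therefore
\[
F(\rho)=\sigma\rho(1-\rho)\big(1+\varepsilon(1-\sigma)+\delta\sigma(1-2\rho)\big).
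\]
For $\varepsilon=0$ we have $\sigma=1$ and $F''=-2+6\delta(2\rho-1)$, so $F$ is concave if $|\delta|\le1/3$. Since $F$ is smooth in $(\rho,\delta,\varepsilon)$ up to $\rho\in\{0,1\}$, Theorem \ref{thm:main} also applies in an open neighbourhood of the segment $\{|\delta|<1/3,\ \varepsilon=0\}$.

The model is attractive only if $\delta=\varepsilon=0$. Indeed, let $\eta\le\eta'$ both show the word $10$ at $(i,i+1)$. Preservation of the order at $i+1$ requires $c(\eta)\le c(\eta')$, and preservation at $i$ requires $c(\eta)\ge c(\eta')$. Similarly, the order of the height functions can be preserved only if $c$ is non-decreasing in $\eta_{i-1}$ and non-increasing in $\eta_{i+2}$, that is, if $\varepsilon\ge|\delta|$.

\subsection{A flux with an inflection point}
\begin{proof}[Proof of Proposition \ref{prop:counter}]
For $\theta>0$ consider the moves
\[
10\to01\ \text{ at rate }1,\qquad0100\to0010\ \text{ at rate }\theta,\qquad1011\to1101\ \text{ at rate }\theta .
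\]
On a torus we have $n_{10}=n_{01}$. Counting the words $010$ and $101$ once by their left and once by their right neighbour gives
\[
n_{0010}+n_{1010}=n_{0100}+n_{0101},\qquad n_{1101}+n_{0101}=n_{1011}+n_{1010}.
\]
Hence $n_{0010}+n_{1101}=n_{0100}+n_{1011}$, and (A1) holds with $V=0$. The flux is
\[
F(\rho)=\rho(1-\rho)+\theta\rho(1-\rho)^3-\theta\rho^3(1-\rho)=\rho(1-\rho)\big(1+\theta(1-2\rho)\big).
\]
No move is possible in the configuration $\eta_i=\one\{i>0\}$. If we start from it, the density converges at all times to $\one\{x>0\}$, which is a weak solution of \eqref{eq:CL}. For this stationary jump, Kru\v zkov's inequality with the constant $k\in(0,1)$ reads $F(k)\ge0$. If $\theta>1$, it fails for $k$ close to $1$.
\end{proof}

For $0<\theta\le1/3$ the flux of the same model is concave, and Theorem \ref{thm:main} applies.

\section{Conclusion and outlook}\label{sec:out}

We have derived the entropy solution of \eqref{eq:CL}, shocks included, from one-dimensional lattice gases with a convex or concave flux. Neither monotonicity nor an artificial viscosity is used. The proof follows the route from a consistency formulation to a dissipative measure-valued limit. It reaches past the smooth regime because of \eqref{eq:key}, which admits test functions that depend on the height.

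Theorem \ref{thm:cons} also holds for fluxes with inflection points, but then it does not identify the limit. Proposition \ref{prop:counter} suggests that the admissible shocks may depend on the microscopic rates, as they do for diffusive-dispersive approximations \cite{LF}. Our argument gives no rate of convergence. It does not cover unbounded occupation numbers, dynamics without a known stationary Gibbs measure, several conserved quantities or higher dimensions.

\begin{thebibliography}{99}

\bibitem{AV} E.~D. Andjel and M.~E. Vares. Hydrodynamic equations for attractive particle systems on $\Z$. \emph{J. Stat. Phys.} 47:265--288, 1987.

\bibitem{BGRS} C.~Bahadoran, H.~Guiol, K.~Ravishankar and E.~Saada. Euler hydrodynamics of one-dimensional attractive particle systems. \emph{Ann. Probab.} 34:1339--1369, 2006.

\bibitem{BMO} D.~Breit, T.~C. Moyo and P.~\"Offner. Discontinuous Galerkin methods for the complete stochastic Euler equations. arXiv:2412.07613, 2024.

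\bibitem{CL} M.~G. Crandall and P.-L. Lions. Viscosity solutions of Hamilton--Jacobi equations. \emph{Trans. Amer. Math. Soc.} 277:1--42, 1983.

\bibitem{DOW} C.~De~Lellis, F.~Otto and M.~Westdickenberg. Minimal entropy conditions for Burgers equation. \emph{Quart. Appl. Math.} 62:687--700, 2004.

\bibitem{DiP} R.~J. DiPerna. Measure-valued solutions to conservation laws. \emph{Arch. Ration. Mech. Anal.} 88:223--270, 1985.

\bibitem{Fr} J.~Fritz. Entropy pairs and compensated compactness for weakly asymmetric systems. \emph{Adv. Stud. Pure Math.} 39:143--171, 2004.

\bibitem{FN} J.~Fritz and K.~Nagy. On uniqueness of the Euler limit of one-component lattice gas models. \emph{ALEA} 1:367--392, 2006.

\bibitem{FT} J.~Fritz and B.~T\'oth. Derivation of the Leroux system as the hydrodynamic limit of a two-component lattice gas. \emph{Comm. Math. Phys.} 249:1--27, 2004.

\bibitem{Ge1} H.-O. Georgii. \emph{Canonical Gibbs Measures}. Lecture Notes in Math. 760, Springer, 1979.

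\bibitem{Ge2} H.-O. Georgii. \emph{Gibbs Measures and Phase Transitions}. De Gruyter, 1988.

\bibitem{GPV} M.~Z. Guo, G.~C. Papanicolaou and S.~R.~S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. \emph{Comm. Math. Phys.} 118:31--59, 1988.

\bibitem{Ho} R.~Holley. Free energy in a Markovian model of a lattice spin system. \emph{Comm. Math. Phys.} 23:87--99, 1971.

\bibitem{Is} H.~Ishii. Uniqueness of unbounded viscosity solution of Hamilton--Jacobi equations. \emph{Indiana Univ. Math. J.} 33:721--748, 1984.

\bibitem{Je} L.~Jensen. \emph{Large deviations of the asymmetric simple exclusion process in one dimension}. PhD thesis, New York University, 2000.

\bibitem{KR} K.~H. Karlsen and N.~H. Risebro. A note on front tracking and the equivalence between viscosity solutions of Hamilton--Jacobi equations and entropy solutions of scalar conservation laws. \emph{Nonlinear Anal.} 50:455--469, 2002.

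\bibitem{KLS} S.~Katz, J.~L. Lebowitz and H.~Spohn. Nonequilibrium steady states of stochastic lattice gas models of fast ionic conductors. \emph{J. Stat. Phys.} 34:497--537, 1984.

\bibitem{KL} C.~Kipnis and C.~Landim. \emph{Scaling Limits of Interacting Particle Systems}. Springer, 1999.

\bibitem{Ko} E.~Kosygina. The behavior of the specific entropy in the hydrodynamic scaling limit. \emph{Ann. Probab.} 29:1086--1110, 2001.

\bibitem{Kr} S.~N. Kru\v zkov. First order quasilinear equations in several independent variables. \emph{Math. USSR Sb.} 10:217--243, 1970.

\bibitem{LF} P.~G. LeFloch. \emph{Hyperbolic Systems of Conservation Laws: The Theory of Classical and Nonclassical Shock Waves}. Birkh\"auser, 2002.

\bibitem{Lig} T.~M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem{Lin} T.~Lindvall. \emph{Lectures on the Coupling Method}. Wiley, 1992.

\bibitem{OVY} S.~Olla, S.~R.~S. Varadhan and H.-T. Yau. Hydrodynamical limit for a Hamiltonian system with weak noise. \emph{Comm. Math. Phys.} 155:523--560, 1993.

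\bibitem{Pa} E.~Yu. Panov. Uniqueness of the solution of the Cauchy problem for a first order quasilinear equation with one admissible strictly convex entropy. \emph{Math. Notes} 55:517--525, 1994.

\bibitem{Re1} F.~Rezakhanlou. Hydrodynamic limit for attractive particle systems on $\Z^d$. \emph{Comm. Math. Phys.} 140:417--448, 1991.

\bibitem{Re2} F.~Rezakhanlou. Continuum limit for some growth models. \emph{Stochastic Process. Appl.} 101:1--41, 2002.

\bibitem{Ro} H.~Rost. Non-equilibrium behaviour of a many particle process: density profile and local equilibria. \emph{Z. Wahrsch. Verw. Gebiete} 58:41--53, 1981.

\bibitem{Ru} D.~Ruelle. \emph{Thermodynamic Formalism}. Addison-Wesley, 1978.

\bibitem{Se} T.~Sepp\"al\"ainen. Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. \emph{Ann. Probab.} 27:361--415, 1999.

\bibitem{Sp} H.~Spohn. \emph{Large Scale Dynamics of Interacting Particles}. Springer, 1991.

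\bibitem{Ta} L.~Tartar. Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV}, pages 136--212. Pitman, 1979.

\bibitem{TV} B.~T\'oth and B.~Valk\'o. Onsager relations and Eulerian hydrodynamic limit for systems with several conservation laws. \emph{J. Stat. Phys.} 112:497--521, 2003.

\bibitem{Va} S.~R.~S. Varadhan. Large deviations for the asymmetric simple exclusion process. \emph{Adv. Stud. Pure Math.} 39:1--27, 2004.

\bibitem{Ya} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. \emph{Lett. Math. Phys.} 22:63--80, 1991.

\end{thebibliography}

\end{document}
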